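# Nil-Hecke algebras and Whittaker D-modules over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ginzburg identified the bi-Whittaker reduction of differential operators on a simply connected complex semisimple group with the spherical affine nil-Hecke algebra. We prove this isomorphism, and the corresponding equivalence of categories, for every split reductive group over every commutative ring and for every value of Planck's constant. No prime is excluded. We determine exactly when the spherical algebra alone controls the Whittaker category. In the classical limit we obtain the Yun–Zhu description of the homology of the affine Grassmannian with no primes inverted, and a uniform presentation of the integral cohomology of flag varieties.

## 1. Introduction

### 1.1. Previous results

For a simply connected complex semisimple group, Ginzburg [Gi, Theorem 1.2.1] proved that the bi-Whittaker reduction of $D(G)$ is the spherical affine nil-Hecke algebra. This also follows from Kostant–Kumar [KK] and Bezrukavnikov–Finkelberg [BF]. The description of bi-Whittaker $D$-modules is due to Ginzburg [Gi, Theorem 1.5.1] and Lonergan [Lo]. Later work treats reductive groups, derived and monoidal structures, and Levi restriction [BG, Ga, GG1, GG2, MWY]. All of it is in characteristic zero.

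The integral and modular versions known to me concern the commutative limit $\hbar=0$ and exclude primes. Yun and Zhu [YZ] describe the homology of the affine Grassmannian by a regular centralizer after inverting the lacing number $\ell_G$. Their torus-equivariant version also inverts a further integer $n_G$. Riche [Ri] constructs Kostant sections and universal centralizers away from bad primes.

Here we prove the quantum statement over $\mathbb Z[\hbar]$. The complex proofs use the Kostant slice, the symmetrizer of $W$, and exactness of Whittaker invariants. None of these is available in general over $\mathbb Z$. Our proof does not assume the complex case.

### 1.2. Definitions

Let $G$ be a pinned split connected reductive group of rank $r$ over $\mathbb Z$, with opposite Borel subgroups $B=TN$ and $\bar B=T\bar N$. Put $X=X^*(T)$ and $\mathfrak t=X_*(T)$. Let $\alpha_i$ $(i\in I)$ be the simple roots of $N$, and let $e_i,f_i,h_i=\alpha_i^\vee$ be the Chevalley generators. Subscripts such as $x_{\mathfrak t}$ denote components in $\mathfrak g=\bar{\mathfrak n}\oplus\mathfrak t\oplus\mathfrak n$.

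Let $\psi\in\mathfrak g^*$ equal $1$ on each $e_i$ and vanish on $\mathfrak t$ and on all other root spaces. Put
$$\Xi=\psi+(\mathfrak n+\bar{\mathfrak n})^\perp\cong\mathfrak t^*.$$

Enveloping algebras and differential operators are taken over $\mathbb Z[\hbar]$, without divided powers. Thus $xy-yx=\hbar[x,y]$, and $\eta f-f\eta=\hbar\,\eta(f)$ for a vector field $\eta$. Put
$$U=U\mathfrak g,\qquad D=D(G),\qquad S=U\mathfrak t=\operatorname{Sym}(\mathfrak t)[\hbar],\qquad K=\operatorname{Frac}S.$$
For $x\in\mathfrak g$, let $x_l,x_r\in D$ be the vector fields of $g\mapsto\exp(-sx)g$ and $g\mapsto g\exp(sx)$. Group actions and invariants are scheme-theoretic. We write $\partial$ for the derivative of an action.

**Whittaker modules.** Let $\mathrm{Wh}$ be the category of $N$-equivariant $U$-modules on which $x=\psi(x)+\hbar\partial_x$ for $x\in\mathfrak n$. Let $\mathcal W$ be the category of $N_l\times N_r$-equivariant $D$-modules on which
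$$x_l=\psi(x)+\hbar\partial_{(x,0)},\qquad x_r=-\psi(x)+\hbar\partial_{(0,x)}\qquad(x\in\mathfrak n).$$
The signs are those of [BF]. Put $\mathfrak n^\psi=\{x-\psi(x)\}$, $\mathfrak n_l^\psi=\{x_l-\psi(x)\}$ and $\mathfrak n_r^\psi=\{x_r+\psi(x)\}$. The universal objects are
$$Q=U/U\mathfrak n^\psi\in\mathrm{Wh},\qquad \mathcal Q=D/D(\mathfrak n_l^\psi+\mathfrak n_r^\psi)\in\mathcal W.$$

Let $k$ be any commutative $\mathbb Z[\hbar]$-algebra. A subscript $k$ denotes base change to $k$, or the category defined in the same way over $k$. The bi-Whittaker reduction is
$$\mathbb W_k=(\mathcal Q_k)^{N\times N}=\operatorname{End}(\mathcal Q_k)^{op}.$$

**Nil-Hecke algebras.** An *affine coroot* is an element $a=\alpha^\vee+n\hbar$ of $S$ with $n\in\mathbb Z$. Define $\mathbb Z[\hbar]$-algebra automorphisms of $S$ by
$$t^\lambda(h)=h+\lambda(h)\hbar,\qquad s_a(h)=h-\alpha(h)a\qquad(h\in\mathfrak t,\ \lambda\in X).$$
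They generate $\widetilde W=X\rtimes W$. Here $W$ is generated by the $s_i=s_{a_i}$ with $a_i=h_i+\hbar$, so it acts by the dot action.

Put $\theta_a=a^{-1}(s_a-1)$ and $\theta_i=\theta_{a_i}$. Let $\mathbb H\subset K\rtimes\widetilde W$ be the ring generated by $S$, $\widetilde W$ and all $\theta_a$. Let $\mathcal H\subset\mathbb H$ be generated by $S$ and the $\theta_i$. Both rings act faithfully on $S$, by independence of characters. They are graded by $\deg\mathfrak t=\deg\hbar=1$ and $\deg\widetilde W=0$.

We use the basis theorem of Kostant–Kumar [KK; Ku, §11.1], with lengths measured from the alcove on which the $a_i$ are positive and define walls:

> $\mathbb H$ has a left and right $S$-basis $\theta_w$ $(w\in\widetilde W)$, with $\deg\theta_w=-\ell(w)$. One has $\theta_v\theta_w=\theta_{vw}$ if lengths add, and $\theta_v\theta_w=0$ otherwise. The $\theta_w$ with $w\in W$ form a basis of $\mathcal H$.

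This holds over $\mathbb Z$ because $\theta_af=s_a(f)\theta_a+\theta_a(f)$ and $\theta_a(S)\subset S$. It has three consequences.

* $\mathbb H$ is free over $\mathcal H$ on either side.
* The left module $\mathcal H$ has a filtration, refining the one by length, with $|W|$ quotients isomorphic to $S$.
* The module $P=\mathbb H\otimes_{\mathcal H}S$ is free over $S$. It is the lattice $\mathbb Hv_0$ in $K\otimes_SP=\bigoplus_{\lambda\in X}Kv_\lambda$, where $v_\lambda=t^\lambda\otimes1$ and $wv_\lambda=v_{w\lambda}$ for $w\in W$.

The spherical algebra is
$$\mathbb H_k^{sph}=\operatorname{End}_{\mathbb H_k}(P_k)^{op}=\{v\in P_k:\theta_iv=0\text{ for all }i\}.$$
If $|W|$ is invertible in $k$, this is $\mathbf e\mathbb H_k\mathbf e$ for the symmetrizer $\mathbf e$.

### 1.3. Results

**Theorem A.** *Let $G$ and $k$ be arbitrary.*

1. *The functor $L(M)=(M/\bar{\mathfrak n}_lM)^{N_r}$ is an equivalence $\mathcal W_k\simeq\mathbb H_k\text{-mod}$, and $L(\mathcal Q_k)=P_k$.*
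2. *It induces an algebra isomorphism $\mathbb W_k\cong\mathbb H_k^{sph}$ extending the Harish-Chandra map on $U_k^G$. If $k$ is graded with $\deg\hbar=1$, this isomorphism is graded for the Kazhdan grading of §2.*
3. *$H^j(N\times N,M)\cong\operatorname{Ext}^j_{\mathbb H_k}(P_k,L(M))$ for all $M\in\mathcal W_k$ and all $j$.*
4. *The following are equivalent:*
   * *(a) $M\mapsto M^{N\times N}$ is exact on $\mathcal W_k$;*
   * *(b) this functor is an equivalence $\mathcal W_k\simeq\mathbb W_k\text{-mod}$;*
   * *(c) $\theta_{w_0}(f)=1$ for some $f\in S_k$, where $w_0\in W$ is the longest element.*

   *In that case $\mathbf e=\theta_{w_0}f\in\mathcal H_k$ is idempotent, $\mathbb W_k\cong\mathbf e\mathbb H_k\mathbf e$, and $\mathbb H_k\cong\operatorname{Mat}_{|W|}(\mathbb W_k)$.*

Taking $k=\mathbb C[\hbar]$ in (2) and setting $\hbar=1$ gives Ginzburg's filtered isomorphism. Taking a field of characteristic $p$ with $\hbar=1$ gives the theorem for crystalline differential operators, for every $p$.

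For a polynomial ring $k=k_0[\hbar]$, condition (c) says that the torsion index [De] of the Langlands dual group is invertible in $k_0$. It holds over $\mathbb Z$ for $GL_n$. It fails for $SL_2$ in characteristic $2$, since $\theta_1(S)\subset2S$. Parts (1)–(3) hold in either case.

We also obtain an integral form of Kostant's description of Whittaker modules [Ko1].

**Theorem B.** *The functor $F(M)=M/\bar{\mathfrak n}M$ is an equivalence $\mathrm{Wh}_k\simeq\mathcal H_k\text{-mod}$, and $F(Q_k)=S_k$.*

Let $G^\vee\supset B^\vee\supset T^\vee$ be the complex dual groups, and let $\mathrm{Gr}$ be the affine Grassmannian of $G^\vee$. Put $S_0=S/\hbar S=\mathcal O(\Xi)=H^*_{T^\vee}(\mathrm{pt};\mathbb Z)$. Define schemes over $\Xi$ by
$$\mathcal J=\{(b,\xi)\in\bar B\times\Xi:\operatorname{Ad}_b^*\xi=\xi\},\qquad
\Gamma=\{(n,\xi)\in N\times\Xi:\xi(\operatorname{Ad}_n\bar{\mathfrak n})=0\}.$$

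**Theorem C.**

1. *$H_*^{T^\vee}(\mathrm{Gr};\mathbb Z)\cong\mathcal O(\mathcal J)$ as Hopf algebras over $S_0$. In particular, $H_*(\mathrm{Gr};\mathbb Z)$ is the coordinate ring of the stabilizer of $\psi$ in $\bar B$.*
2. *$H^*_{T^\vee}(G^\vee/B^\vee;\mathbb Z)\cong\mathcal O(\Gamma)$ as $S_0$-algebras. In particular,*
$$H^*(G^\vee/B^\vee;\mathbb Z)\cong\mathcal O(N)\big/\big(\psi(\operatorname{Ad}_ny):y\in\bar{\mathfrak n}\big).$$

Part (1) removes the denominators $\ell_Gn_G$ of [YZ] by using the coadjoint representation in place of the adjoint one. Over $\mathbb C$, part (2) is due to Akyildiz–Carrell [AC] and Brion–Carrell [BC].

**Sources of the method.** The Miura module $L(\mathcal Q)$ and the restriction to the big cell come from [Gi]. The support argument of §5 adapts [MS]. Reduction to rank one in codimension one follows [BFM, BF]. In §2 we use the cells of Peterson's variety [Ko2]. The operators of §4 are modelled on Zhelobenko's operators.

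Until §7.3 we work with $k=\mathbb Z[\hbar]$.

## 2. Two flat maps

Grade $\mathcal O(G)$, $\mathcal O(N)$ and $\mathcal O(\bar B)$ using conjugation by $\rho^\vee$, so that the coordinate on the root subgroup of $\alpha$ has degree $\operatorname{ht}\alpha$. The *Kazhdan grading* of $U$ and $D$ is given by
$$\deg\hbar=\deg\mathfrak t=1,\qquad\deg\mathfrak g_\alpha=1-\operatorname{ht}\alpha.$$
The corresponding $\mathbb G_m$-actions contract $N$ to $1$ and $\psi+\mathfrak n^\perp$ to $\psi$.

**Lemma 1.** *The coadjoint action maps*
$$m_1:N\times\Xi\to\psi+\mathfrak n^\perp,\qquad m_2:\bar B\times\Xi\to\bar{\mathfrak n}^\perp$$
*are flat. Over an algebraically closed field, the only $n\in N$ with $\psi(\operatorname{Ad}_n\bar{\mathfrak n})=0$ is $n=1$.*

*Proof.* All four schemes are smooth over $\mathbb Z$. By the fibrewise criterion for flatness we may work over an algebraically closed field. It then suffices to show that nonempty fibres have the expected dimension. We use the identity
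$$\psi(\operatorname{Ad}_ue_i)=1\qquad(u\in\bar N).\tag{1}$$

Suppose $\psi(\operatorname{Ad}_n\bar{\mathfrak n})=0$, and write $n\in uw\bar B$ with $u\in\bar N$. By (1), $\operatorname{Ad}_w\bar{\mathfrak n}$ contains no $e_i$. Hence $w=1$ and $n=1$. So $m_1^{-1}(\psi)$ is a point. The map $m_1$ is an equivariant map between positively weighted affine spaces of equal dimension. It is therefore finite and flat.

Now consider $m_2$. For $I'\subset I$, let $\bar N_{I'}$ and $w_{I'}$ be the negative unipotent subgroup and the longest element of the corresponding Levi subgroup. Let $C_{I'}\subset\bar N_{I'}$ be defined by $\psi(\operatorname{Ad}_u\mathfrak g_\alpha)=0$ for all roots $\alpha$ of this Levi of height at least $2$. We prove $\dim C_I\le|I|$ by induction on $|I|$.

Put $\mathfrak m=\bigoplus_{\operatorname{ht}\alpha\le-2}\mathfrak g_\alpha$, and consider the projective variety
$$Y=\{g\bar B\in G/\bar B:\psi(\operatorname{Ad}_g\mathfrak m)=0\}.$$
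Suppose $Y$ meets $\bar Nw\bar B/\bar B$. By (1), each $w^{-1}\alpha_i$ is either positive or minus a simple root. Let $I'$ be the set of indices of the second kind, and put $v=w^{-1}w_{I'}$. For $j\in I'$ the root $v\alpha_j$ is simple. For $i\notin I'$, the root $v\alpha_i$ lies outside the span of these simple roots, and is congruent modulo that span to the positive root $w^{-1}\alpha_i$. So it is positive too. Thus $v=1$ and $w=w_{I'}$.

The cell of $w_{I'}$ is isomorphic to $\bar N_{I'}$. The space $\operatorname{Ad}_{w_{I'}}\mathfrak m$ is the sum of the Levi root spaces of height at least $2$ and a subspace of $\bar{\mathfrak n}$. Hence $Y$ meets this cell in $C_{I'}$.

Let $C$ be a positive-dimensional irreducible component of the affine variety $C_I$. Its closure in $Y$ meets the divisor complementary to the big cell, in dimension $\dim C-1$. This intersection lies in the union of the $C_{I'}$ with $I'\ne I$. By induction, $\dim C\le|I|$.

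If $ut\in\bar B$ fixes $\psi$, then $t$ is central and $u\in C_I$. So the stabilizer $\bar B_\psi$ has dimension at most $r$. Semicontinuity and the contracting action give $\dim\bar B_\xi\le r$ for all $\xi\in\Xi$. The group $\bar B$ preserves the restriction to $\mathfrak t$ of an element of $\bar{\mathfrak n}^\perp$. Hence each nonempty fibre of $m_2$ is a coset of one $\bar B_\xi$. The expected fibre dimension is $r$, so $m_2$ is flat. ∎

## 3. Vanishing of homology

Write $H_j(\bar{\mathfrak n},M)$ and $H_j(\mathfrak n^\psi,M)$ for Tor over $U\bar{\mathfrak n}$ and $U\mathfrak n$ against the characters $0$ and $\psi$. These groups are computed by Chevalley–Eilenberg complexes, which become Koszul complexes when $\hbar M=0$.

**Lemma 2.**

(a) *For $M\in\mathrm{Wh}$ and $j>0$, we have $H_j(\bar{\mathfrak n},M)=0$. The functor $F$ is exact and faithful.*

(b) *Let $M$ be a graded $(S,U)$-bimodule over $\mathbb Z[\hbar]$. Suppose it has an $S$-linear $\bar B$-action, compatible with $U$ and the grading, such that*
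$$my=y_{\mathfrak t}m-\hbar\partial_ym\qquad(y\in\bar{\mathfrak b}).$$
*Then $H_j(\mathfrak n^\psi,M)=0$ for $j>0$.*

*Proof.* First suppose $\hbar M=0$. Then $M$ is an equivariant quasi-coherent sheaf on the target of $m_1$, respectively $m_2$. The groups in question are $\operatorname{Tor}_j(\mathcal O(\Xi),M)$. By equivariance, the derived pullback of $M$ along $m_i$ is its derived restriction to $\Xi$, tensored with the coordinate ring of the group. Since $m_i$ is flat, the higher Tor groups vanish.

In (a) we may assume that $M$ is graded. Indeed, replace it by $M[z^{\pm1}]$, graded by powers of $z$, and insert in the action and coaction the powers of $z$ that make them homogeneous. Each graded piece of the new Chevalley–Eilenberg complex is the old complex.

In both cases $M$ is now the directed union of the subobjects generated by finitely generated graded subgroups $M_0$ stable under the group. So we may assume $M$ is generated by one such $M_0$.

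* In (a), $M=U\bar{\mathfrak b}\cdot M_0$. It is noetherian and bounded below in degree, and so its homology is bounded below.
* In (b), $M=S\cdot M_0\cdot U\mathfrak n$ is finitely generated over the noetherian ring $S\otimes_{\mathbb Z[\hbar]}U\mathfrak n$. Its homology is therefore finitely generated over $S$, hence bounded below.

The $\hbar$-power torsion of $M$ has a finite filtration by objects killed by $\hbar$. So we may assume that $\hbar$ is injective on $M$. For $j>0$, the vanishing of $H_j(M/\hbar M)$ makes $\hbar$ surjective on $H_j(M)$. As this group is bounded below, it is zero.

Thus $F$ is exact. For a nonzero finitely generated graded $M\in\mathrm{Wh}$, the lowest graded piece survives in $F(M)$, because $\bar{\mathfrak n}$ has positive degrees. Exactness and the reductions above give $F(M)\ne0$ for every $M\ne0$. ∎

## 4. Demazure operators on Whittaker modules

Let $\mathcal E$ be the ring of natural additive endomorphisms of $F$. It contains $S$. By the PBW theorem, $F(Q)=S$.

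**Proposition 3.** *The functor $F$ is an equivalence $\mathrm{Wh}\simeq\mathcal E\text{-mod}$. The ring $\mathcal E$ acts faithfully on $F(Q)=S$ and contains $\mathcal H$. The abelian group $\mathcal E/\mathcal H$ is torsion.*

*Proof.* **The right adjoint.** For an $S$-module $Y$, put $R(Y)=\mathcal O(N)\otimes Y$. Let $N$ act by right translation, and let $x\in\mathfrak g$ act by
$$(x\phi)(n)=\big((\operatorname{Ad}_nx)_{\mathfrak t}+\psi(\operatorname{Ad}_nx)\big)\phi(n)+\hbar\,\tfrac{d}{ds}\big|_{0}\,\phi\big(\exp(s(\operatorname{Ad}_nx)_{\mathfrak n})\,n\big).\tag{2}$$
It suffices to check the relations of $U$ for $Y=S$, and hence at complex points $(\nu,\hbar)$ of $\operatorname{Spec}S$ with $\hbar\ne0$. There (2) is $\hbar$ times infinitesimal right translation on the locally defined functions
$$\bar ntn\longmapsto t^{\nu/\hbar}e^{\psi(\log n)/\hbar}\phi(n).$$
So the relations hold, and $R(Y)\in\mathrm{Wh}$.

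By Frobenius reciprocity, evaluation at $1$ identifies $N$-maps $M\to R(Y)$ with additive maps $M\to Y$. By (2), the $U$-linear ones correspond to the $S$-linear maps that kill $\bar{\mathfrak n}M$. Thus $R$ is right adjoint to $F$.

Put $A=FR(S)$, so that $FR=A\otimes_S-$. Both $F$ and $R$ are exact, so $A$ is flat as a right $S$-module. It is nonnegatively graded, and
$$A/AS_{>0}=\mathcal O(N)/(\psi(\operatorname{Ad}_ny):y\in\bar{\mathfrak n}).$$
This quotient is flat over $\mathbb Z$, hence free in each degree. By Lemma 1 it is a zero-dimensional complete intersection over $\mathbb Q$. Its Hilbert series is therefore
$$\prod_{\alpha>0}\frac{1-q^{\operatorname{ht}\alpha+1}}{1-q^{\operatorname{ht}\alpha}}=\sum_{w\in W}q^{\ell(w)},$$
by the Kostant–Macdonald identity [Ma]. Flatness and graded Nakayama show that $A$ is a free right $S$-module with this graded rank.

By Beck's theorem, an exact faithful functor with a right adjoint is comonadic. So $\mathrm{Wh}$ is the category of comodules over the $S$-coring $A$. Since $A$ is finite free, these are the modules over the dual ring $\operatorname{Hom}_S(A,S)$, and $F$ is the forgetful functor. Hence
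$$\mathcal E=\operatorname{Hom}_S(A,S).\tag{3}$$
This is a free left $S$-module with generators of degrees $-\ell(w)$, $w\in W$. Its action on $F(Q)$ is graded.

**The operators.** Fix $i$, and write $e,f,h,\alpha$ for $e_i,f_i,h_i,\alpha_i$. Let the root subgroup $x_i(c)$ act on $M\in\mathrm{Wh}$ by $\sum c^nE^{(n)}$. Then $e=1+\hbar E^{(1)}$. For $y\in\mathfrak t$ we have
$$\operatorname{Ad}_{x_i(c)}f=f+ch-c^2e,\qquad\operatorname{Ad}_{x_i(c)}y=y-c\alpha(y)e.$$
With $E^{(-1)}=0$, it follows that for $n\ge1$
$$\begin{aligned}
E^{(n)}f&=fE^{(n)}+(h-(n-1)\hbar)E^{(n-1)}-E^{(n-2)},\\
E^{(n)}y&=(y-n\hbar\alpha(y))E^{(n)}-\alpha(y)E^{(n-1)}.
\end{aligned}$$
Define $\Theta_i:M\to F(M)$ by the locally finite sum
$$\Theta_i=\sum_{n\ge1}c_nE^{(n)},\qquad c_1=1,\quad c_{n+1}=c_n(h-(n-1)\hbar).\tag{4}$$
By the first identity, $\Theta_if$ telescopes to zero. The other negative root spaces span an $x_i(c)$-stable subspace of $\bar{\mathfrak n}$, so $\Theta_i$ also kills their images in $M$. Therefore $\Theta_i\in\mathcal E$. The second identity gives
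$$\Theta_iy=s_i(y)\Theta_i-\alpha(y).$$
Since $\Theta_i$ kills $1\in F(Q)$, it acts on $S$ as $\theta_i$.

So the image of $\mathcal E$ in $\operatorname{End}(S)$ contains $\mathcal H$, which has rank $|W|$ over $S$. Since $\mathcal E$ is free of rank $|W|$, it acts faithfully. Finally, $\mathcal H\subset\mathcal E$ have the same finite rank over $\mathbb Z$ in each degree, so the quotient is torsion. ∎

## 5. Restriction to the big cell

Regard $M\in\mathcal W$ as an object of $\mathrm{Wh}$ through its left structure. Put $\Omega=\bar BN$ and $M_\Omega=\mathcal O(\Omega)\otimes_{\mathcal O(G)}M$.

**Lemma 4.** *The map $F(M)\to M_\Omega/\bar{\mathfrak n}_lM_\Omega$ is an isomorphism.*

*Proof.* Let $M'$ be the kernel or the cokernel of $M\to M_\Omega$. It is an $N_r$-equivariant $D$-module that satisfies the right Whittaker condition and vanishes on $\Omega$. It suffices to show $H_j(\bar{\mathfrak n}_l,M')=0$ for all $j\ge0$.

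Let $\pi:G\to Y=\bar N\backslash G$ be the projection. The complex $\bigwedge^\bullet\bar{\mathfrak n}\otimes\pi_*M'$ is a bounded complex of quasi-coherent sheaves with no higher cohomology. So it suffices to show that each of its homology sheaves $\mathcal F$ is zero.

Vector fields invariant under left translation by $\bar N$ act on this complex. We claim that the vertical ones act by zero on $\mathcal F$. Locally $G=\bar N\times V$, and they are $\mathcal O(V)$-combinations of left-invariant fields on $\bar N$. Such a field lies in $\bar{\mathfrak n}_lD(\bar N)$ because $\bar N$ is unimodular. It therefore acts by zero on the functor $H_0(\bar{\mathfrak n}_l,-)$ on $D(\bar N)$-modules, and hence on its derived functors $H_j$. This proves the claim. Thus $\mathcal F$ is an $N_r$-equivariant $D$-module on $Y$ satisfying the right Whittaker condition.

The sheaf $\mathcal F$ vanishes on the open Bruhat cell. Add the other cells one at a time, so that each new cell $C=\bar N\backslash\bar BwN$ is closed in the open union obtained so far. On that union we may assume $\mathcal F$ is supported on $C$. It suffices to show that the subsheaf $\mathcal F'$ killed by the ideal of $C$ is zero. This is an $N_r$-equivariant sheaf on the affine scheme $C$.

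Since $w\ne1$, there is an $i$ with $w\alpha_i<0$. The root subgroup of $\alpha_i$ fixes $C_0=Tw\subset C$ pointwise. The chart $TNw$ is a product $C\times\mathbb A^m$, with coordinates $y_j$ on the second factor. In this chart
$$e_{i,r}=\sum_jg_j\eta_j+\sum_{j,j'}b_{jj'}\,y_{j'}\frac{\partial}{\partial y_j},$$
where the $\eta_j$ are vector fields on $C$ and the $g_j$ vanish on $C_0$. The trace $\sum b_{jj}$ also vanishes on $C_0$, because $\mathbb G_a$ acts unipotently on the conormal bundle there.

On $\mathcal F'$ the second sum acts as $-\hbar\sum b_{jj}$. Hence $e_{i,r}\mathcal F'\subset\mathcal I_{C_0}\mathcal F'$. But $e_{i,r}+1=\hbar\partial_{(0,e_i)}$ is locally nilpotent on the global sections of $\mathcal F'$, so $e_{i,r}$ is bijective on them. Therefore $\mathcal F'|_{C_0}=0$. Equivariance and faithful flatness of $C_0\times N\to C$ give $\mathcal F'=0$. ∎

By Lemma 4, $F(M)$ is an $N_r$-equivariant $\mathcal O(T\times N)$-module. Descent gives
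$$F(M)\cong\mathcal O(N)\otimes L(M).\tag{5}$$
So $L$ is exact and faithful, and it commutes with direct sums.

The function $\bar ntn\mapsto\lambda(t)$ acts on $L(M)$. We denote it by $t^\lambda$; it satisfies $t^\lambda h=(h+\lambda(h)\hbar)t^\lambda$ for $h\in\mathfrak t$. The $N_r$-coaction on $M$ is a morphism in $\mathrm{Wh}$. Hence $\mathcal E$ acts on $L(M)$, and exactness of $F$ gives
$$L(M)=F(M^{N_r}).\tag{6}$$

## 6. The Miura module

### 6.1. A presentation

The functor $M\mapsto M^{N_r}$ from $\mathcal W$ to $\mathrm{Wh}$ has the left adjoint
$$\operatorname{Ind}M=(D/D\mathfrak n_r^\psi)\otimes_UM,$$
where $U$ acts on the first factor by right multiplication by the $x_l$. We have $\operatorname{Ind}Q=\mathcal Q$.

Write points of $\Omega$ as $bn$ with $b=ut\in\bar NT$. Modulo $D(\Omega)\mathfrak n_r^\psi$, the operator $x_l$ equals
$$\mu(x)=\eta_x+\psi(\operatorname{Ad}_b^{-1}x)\in D(\bar B).$$
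Here $\eta_x$ is the vector field induced by $x_l$ on the open subset $\bar B\subset G/N$. For a basis $y_j$ of $\bar{\mathfrak b}$,
$$\eta_x=\sum_jc_{j,x}\,y_{j,l},\qquad\text{where}\quad\sum_jc_{j,x}(u)\,y_j=\operatorname{Ad}_u\big((\operatorname{Ad}_u^{-1}x)_{\bar{\mathfrak b}}\big).$$
Lemma 4 now gives
$$L(\operatorname{Ind}M)=\mathbb V\otimes_UM,\qquad\mathbb V=D(\bar B)/\bar{\mathfrak n}_lD(\bar B)=S\otimes\mathcal O(\bar B),\tag{7}$$
with $U$ acting on the right through $\mu$. Moving vector fields to the left, we find for $\phi\in\mathcal O(\bar B)$
$$\phi\cdot x=\big((\operatorname{Ad}_b^{-1}x)_{\mathfrak t}+\psi(\operatorname{Ad}_b^{-1}x)\big)\phi-\hbar\big(\eta_x(\phi)+d_x\phi\big),\tag{8}$$
where $d_x=\sum_jy_{j,l}(c_{j,x})\in\mathcal O(\bar N)$.

Give the coordinate $u_\alpha$ on the root subgroup of $-\alpha$ the *weight* $\alpha$. This grades $\mathcal O(\bar N)$ and each $\mathbb V_\lambda=S\otimes\mathcal O(\bar N)t^\lambda$. For $x\in\mathfrak g_\alpha$, the function $d_x$ has weight $\alpha$.

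Let $u_i=u_{\alpha_i}$, normalized by $u_i(\exp cf_i)=c$. A calculation in $SL_2$ gives
$$(\operatorname{Ad}_b^{-1}e_i)_{\mathfrak t}=h_iu_i,\qquad\psi(\operatorname{Ad}_b^{-1}e_i)=t^{-\alpha_i},\qquad\eta_{e_i}(u_i)=u_i^2.$$
By weight, $d_{e_i}$ is a multiple of $u_i$. The identities $(1\cdot e_i)\cdot f_i=\hbar h_i$ and $u_i\cdot f_i=\hbar$ show that this multiple is zero. Hence
$$u_i^n\cdot e_i=(h_i-n\hbar)u_i^{n+1}+u_i^nt^{-\alpha_i}.\tag{9}$$

Put $\mathbb M=L(\mathcal Q)=\mathbb V/\mathbb V\mathfrak n^\psi$, and let $v_\lambda\in\mathbb M$ be the class of $t^\lambda$.

**Lemma 5.** *The $S$-module $\mathbb M$ is torsion-free, and $\operatorname{Tor}_1^U(\mathbb V,Q)=0$. There is a $W$-equivariant $S$-linear map $\epsilon:\mathbb M\to S$ with $\epsilon(v_\lambda)=1$ for all $\lambda$.*

*Proof.* Let $\bar B$ act on $\mathbb V$ by left translation. By (8), Lemma 2(b) applies to $\mathbb V$, and to $\mathbb V/s\mathbb V$ for every nonzero homogeneous $s\in S$. The first case gives the Tor vanishing. The second shows that $s$ is injective on $\mathbb M$. Since $\mathbb M$ is graded, it is torsion-free.

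Let $\delta\in\mathcal W$ be the quotient of $\mathcal Q$ by the submodule generated by the ideal of $N$ in $\mathcal O(G)$. Let $\mathcal I_1\subset\mathcal O(\bar B)$ be the ideal of $1$. Then
$$L(\delta)=\mathbb V/(\mathbb V\mathfrak n^\psi+S\otimes\mathcal I_1).$$
For $x\in\mathfrak n$, both $\eta_x$ and $d_x$ vanish at $1$. So (8) gives $\mathbb V\mathfrak n^\psi\subset S\otimes\mathcal I_1$, and $L(\delta)=S$. Its generator comes from an $N_l$-invariant vector, so it is fixed by $W$, by (4). Take $\epsilon=L(\mathcal Q\to\delta)$. ∎

### 6.2. Identification with $P$

In this subsection and in §7.1, **assume that the derived group of $G$ is simply connected**. Then every coroot is primitive in $\mathfrak t$, and every affine coroot is $\widetilde W$-conjugate to some $a_i$. In particular, $\mathcal H$ and the $t^\lambda$ generate $\mathbb H$.

**Lemma 6.** *Let $\mathfrak p\subset S$ be a prime of height at most one.*

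(a) *If $\mathfrak p$ contains no affine coroot, the $v_\lambda$ span $\mathbb M_{\mathfrak p}$.*

(b) *If $\mathfrak p=(a_i)$, the classes of the $u_i^nt^\lambda$ span $\mathbb M_{\mathfrak p}$.*

*Proof.* Let $\phi*x$ be given by (8) with the $\psi$-term omitted. This is also a right $U$-action, obtained by the same construction with $\psi=0$. It preserves each $\mathbb V_\lambda$, and a root vector $e_\alpha$ raises weights by $\alpha$. For $\alpha>0$ we have in $\mathbb M$
$$\phi*e_\alpha\equiv\big(\psi(e_\alpha)-\psi(\operatorname{Ad}_b^{-1}e_\alpha)\big)\phi.$$
The right side involves only weights of smaller height than the left side.

Let $Y_{\lambda,\beta}$ be the weight-$\beta$ part of $\mathbb V_\lambda/\mathbb V_\lambda*\mathfrak n$. It is finitely generated over $S$. By induction on height, it suffices to show that $(Y_{\lambda,\beta})_{\mathfrak p}=0$ for $\beta\ne0$ in case (a), and for $\beta\notin\mathbb N\alpha_i$ in case (b). By Nakayama's lemma we may check this over the residue field $\kappa$ of any prime containing $\mathfrak p$.

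Suppose $\mathfrak p$ is $(\hbar)$ or is generated by a prime number. Use a prime $(p,\hbar)$ containing it. Then $e_\alpha$ acts by multiplication by
$$(\operatorname{Ad}_u^{-1}e_\alpha)_{\mathfrak t}=\pm\alpha^\vee u_\alpha+(\text{terms of order at least two in the coordinates}).$$
Each $\alpha^\vee$ is nonzero in $\kappa$. So these homogeneous functions generate the ideal of $1$ in $\kappa[\bar N]$, and only $\beta=0$ survives.

In all other cases the residue field $\kappa$ of $\mathfrak p$ has characteristic zero, and $\hbar\ne0$ in $\kappa$. After dividing the action by $\hbar$, the weight-graded dual of $\kappa\otimes_S\mathbb V_\lambda$ is an ordinary $\mathfrak g_\kappa$-module. Since $\bar{\mathfrak n}$ acts on $\mathcal O(\bar N)$ by translation, this dual is freely generated over $\bar{\mathfrak n}_\kappa$ by evaluation at $1$. It is thus the Verma module of highest weight
$$\nu(h)=h/\hbar+\lambda(h).$$
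The dual of $\kappa\otimes Y_{\lambda,\beta}$ is its space of singular vectors of weight $\nu-\beta$.

By the Bernstein–Gelfand–Gelfand theorem [Hu, §5.1], a nonzero such vector exists only if $\beta$ lies in the span of the roots $\alpha$ with $\nu(\alpha^\vee)\in\mathbb Z$. That condition on $\alpha$ says that some $\alpha^\vee+n\hbar$ lies in $\mathfrak p$. No root satisfies it in case (a), and only $\pm\alpha_i$ do in case (b). ∎

**Proposition 7.** *There is an isomorphism $\mathbb M\cong P$ that matches the $v_\lambda$ and is compatible with $\mathcal H$ and the $t^\lambda$.*

*Proof.* By Lemmas 5 and 6, $\mathbb M$ embeds in $K\otimes_S\mathbb M$, which is spanned by the nonzero vectors $v_\lambda$.

Each $z\in U^G$ is an endomorphism of $Q$. It therefore acts on the right of $\mathbb M$, commuting with $\mathcal E$ and the $t^\lambda$. Write $z\in\operatorname{hc}(z)+\bar{\mathfrak n}U$ with $\operatorname{hc}(z)\in S$. Then
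$$v_\lambda z=t^\lambda(\operatorname{hc}(z))\,v_\lambda.$$
By Harish-Chandra's theorem over $\mathbb Q$, the elements $\operatorname{hc}(z)$ generate the field $K^W$. A nontrivial translation does not fix $K^W$, by Galois theory. So these eigencharacters are distinct, and the $v_\lambda$ form a $K$-basis.

For $w\in W$, the vector $wv_\lambda$ has the same eigencharacter as $v_{w\lambda}$. The two are therefore proportional, and applying $\epsilon$ shows that they are equal. This identifies $K\otimes\mathbb M$ with $K\otimes P$ as $K\rtimes\widetilde W$-modules. Since $\mathbb M$ is stable under $\mathcal H$ and the $t^\lambda$, it is an $\mathbb H$-submodule containing $P=\mathbb Hv_0$.

Fix $i$. Let $m_n\in\mathbb M$ be the class of $u_i^n$, and put $b_n=h_i-n\hbar$. By (9),
$$b_nm_{n+1}=(1-t^{-\alpha_i})m_n.$$
Also $s_{b_n}=t^{-\alpha_i}s_{b_{n-1}}$, and $s_{b_{-1}}=s_i$ fixes $m_0=v_0$. If $s_{b_{n-1}}$ fixes $m_n$, these identities give
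$$m_{n+1}=-\theta_{b_n}m_n,$$
which is fixed by $s_{b_n}$. By induction, all $m_n$ lie in $P$, and so do all $t^\lambda m_n$.

Lemma 6 now gives $\mathbb M_{\mathfrak p}=P_{\mathfrak p}$ for $\mathfrak p=(a_i)$, and for every height-one prime containing no affine coroot. The remaining height-one primes are $\widetilde W$-conjugate to some $(a_i)$, so equality holds at all of them. Since $P$ is free over the normal domain $S$,
$$\mathbb M\subset\bigcap_{\operatorname{ht}\mathfrak p=1}P_{\mathfrak p}=P.\qquad∎$$

## 7. Proofs of Theorems A and B

### 7.1. Simply connected derived group

**The equality $\mathcal E=\mathcal H$.** Let $\phi\in\mathcal E$. By Proposition 3 we can write
$$\phi=\sum_{w\in W}q_w\theta_w=\sum_{w\in W}c_ww,\qquad q_w\in\mathbb Q\otimes S,\quad c_w\in K.$$
Choose $\lambda\in X$ with trivial stabilizer in $W$. Then $\phi v_\lambda=\sum c_wv_{w\lambda}$ lies in $\mathbb M$. By Lemma 6(a), each $c_w$ lies in the localization $S_{pS}$, for every prime number $p$. Since $W\subset\mathcal H$, the same holds for each $q_w$. Hence $q_w\in S$. This proves Theorem B in the present case.

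**The two-sided category.** Let $\Pi_0\in\mathrm{Wh}$ correspond to the module $\mathcal H$, and put $\Pi=\operatorname{Ind}\Pi_0$. By (6),
$$\operatorname{Hom}_{\mathcal W}(\Pi,M)=F(M^{N_r})=L(M).$$
Since $L$ is exact, faithful and commutes with direct sums, $\Pi$ is a small projective generator. Hence $L$ is an equivalence $\mathcal W\simeq\mathbb E\text{-mod}$, where $\mathbb E=\operatorname{End}(L)\cong L(\Pi)$. It remains to show $\mathbb E=\mathbb H$.

The object $\Pi_0$ has a finite filtration with quotients $Q$. This filtration splits over $\mathbb Q$, because $\mathbb Q\otimes S$ is projective over $\mathbb Q\otimes\mathcal H$. By (7) and Lemma 5, $\mathbb E$ has a filtration with quotients $\mathbb M=P$. So it is torsion-free and embeds, as a left module, in
$$\mathbb Q\otimes\mathbb E\cong(\mathbb Q\otimes P)^{|W|}.$$
Thus $\mathbb E$ acts faithfully on $P$. So does $\mathbb H$, since $S$ is a quotient of $P$. The generators $\mathcal H$ and $t^\lambda$ of $\mathbb H$ come from $\mathbb E$. Proposition 7 therefore gives $\mathbb H\subset\mathbb E$.

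Consider the natural map of right exact functors on $\mathrm{Wh}$
$$\mathbb H\otimes_{\mathcal H}F(M)\longrightarrow L(\operatorname{Ind}M).$$
It is surjective for $M=Q$, by Proposition 7. By the filtration it is surjective for $M=\Pi_0$, where it is the inclusion $\mathbb H\subset\mathbb E$. This proves A(1) in the present case.

### 7.2. Arbitrary $G$

Choose a central extension $1\to Z\to G'\to G\to1$, where $Z$ is a split torus and $G'$ has simply connected derived group. For example, take as cocharacter lattice the direct sum of the coroot lattice and $\mathfrak t$, with coroots $(\alpha^\vee,0)$, mapping to $\mathfrak t$ by addition. A dash marks objects attached to $G'$, and $\mathfrak z=\operatorname{Lie}Z$.

The category $\mathrm{Wh}$ consists of the objects of $\mathrm{Wh}'$ killed by $\mathfrak z$, and $\mathcal H=\mathcal H'/(\mathfrak z)$. Theorem B for $G$ follows.

The rings $D'$ and $\mathbb H'$ are graded by $X^*(Z)$. The elements of $U'$ and $\mathcal H'$ have degree zero, and $t^\lambda$ has degree $\lambda|_Z$. Both rings are strongly graded: the first because $G'\to G$ is a $Z$-torsor, and the second because the $t^\lambda$ are units. So graded modules over each are equivalent to modules over its degree-zero part. The PBW basis and the basis $\theta_w$ show that
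$$D'_0/(\mathfrak z)=D,\qquad\mathbb H'_0/(\mathfrak z)=\mathbb H.$$
Thus $\mathcal W$ is the category of graded objects of $\mathcal W'$ whose degree-zero part is killed by $\mathfrak z$. The category $\mathbb H\text{-mod}$ is obtained from $\mathbb H'\text{-mod}$ in the same way.

The functor $L'$ takes graded objects to graded modules. The object $\Pi'$ is graded, with $\Pi'_0$ in degree zero, and $L'(\Pi')=\mathbb H'$ as graded modules. So the inverse functor $\Pi'\otimes_{\mathbb H'}-$ also respects gradings. Taking degree-zero parts gives the equivalence $L$ for $G$. It sends $\mathcal Q=\mathcal Q'_0/\mathfrak z\mathcal Q'_0$ to $P'_0/\mathfrak zP'_0=P$.

### 7.3. Arbitrary $k$, and parts (2)–(4)

An object of $\mathcal W_k$ is an object $M\in\mathcal W$ with a $\mathbb Z[\hbar]$-algebra map $k\to\operatorname{End}(M)$. The other categories over $k$ have the same description. Our equivalences are $\mathbb Z[\hbar]$-linear and commute with $k\otimes-$. This proves Theorem B and A(1) in general.

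**Part (2).** Take endomorphism rings in $L(\mathcal Q_k)=P_k$. The resulting isomorphism is the restriction of the projection $\mathcal Q_k\to F(\mathcal Q_k)$ to invariants. It therefore preserves degrees and sends $z\in U_k^G$ to $\operatorname{hc}(z)v_0$.

**Part (3).** Each $M\in\mathrm{Wh}_k$ embeds in $RF(M)$, which is $N$-acyclic. So $H^j(N,-)$ are the derived functors of $\operatorname{Hom}(Q_k,-)$, and
$$H^j(N,M)=\operatorname{Ext}^j_{\mathcal H_k}(S_k,F(M)).$$
For $M\in\mathcal W_k$, the Hochschild complex of $N_r$ is a complex in $\mathrm{Wh}_k$. Hence $F(H^j(N_r,M))=H^j(N_r,F(M))$, which vanishes for $j>0$ by (5). As $F$ is faithful, $H^j(N_r,M)=0$ for $j>0$. Using (6) and freeness of $\mathbb H_k$ over $\mathcal H_k$, we obtain
$$H^j(N\times N,M)=\operatorname{Ext}^j_{\mathcal H_k}(S_k,L(M))=\operatorname{Ext}^j_{\mathbb H_k}(P_k,L(M)).$$

**Part (4).** A section of $\mathcal H_k\to S_k$ is given by an element $\mathbf e$ with $\mathbf e(1)=1$ and $\theta_i\mathbf e=0$ for all $i$. In the right $S_k$-basis $\theta_w$, the second condition says that $\mathbf e=\theta_{w_0}f$ for some $f\in S_k$. So (c) holds exactly when $S_k$ is projective over $\mathcal H_k$.

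In that case $\mathbf e$ is idempotent and $S_k\cong\mathcal H_k\mathbf e$. The length filtration splits, so $\mathcal H_k\cong S_k^{|W|}$ and $\mathbb H_k\cong P_k^{|W|}$. This gives (b) and the last assertions. Clearly (b) implies (a).

If (a) holds, $P_k$ is projective over $\mathbb H_k$, and hence over $\mathcal H_k$. The action of $\mathbb H_k$ on $S_k$ splits the inclusion $S_k\to P_k$. So $S_k$ is projective, and (c) holds. ∎

## 8. Proof of Theorem C

We use the integral localization theorems of Kostant–Kumar, Arabia and Peterson [Ku, §11.3; La] in the following form.

* $H_*^{T^\vee}(\mathrm{Gr};\mathbb Z)=P/\hbar P$, with the Schubert classes given up to sign by the nonzero $\theta_wv_0$. The $v_\lambda$ are the fixed-point classes. They are group-like, satisfy $v_\lambda v_{\lambda'}=v_{\lambda+\lambda'}$, and form a basis over $\operatorname{Frac}S_0$.
* $H^*_{T^\vee}(G^\vee/B^\vee;\mathbb Z)=\operatorname{Hom}_{S_0}(\mathcal H/\hbar\mathcal H,S_0)$. Evaluation at the elements $w\in W$ is restriction to the fixed points, and it embeds this ring in $\prod_WS_0$.

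**Part (1).** Modulo $\hbar$, formula (8) is multiplication by the function $(b,\xi)\mapsto\xi(\operatorname{Ad}_b^{-1}x)$ on $\bar B\times\Xi$. The equation $\operatorname{Ad}_b^*\xi=\xi$ holds automatically on $\bar{\mathfrak b}$. Hence $\mathbb M/\hbar\mathbb M=\mathcal O(\mathcal J)$.

Theorem A gives an isomorphism of free $S_0$-modules $\mathcal O(\mathcal J)\cong P/\hbar P$ sending the character $t^\lambda$ to $v_\lambda$. It respects the Hopf operations on these elements, which form a basis over $\operatorname{Frac}S_0$. So it is an isomorphism of Hopf algebras.

**Part (2).** By (2), $A/\hbar A=\mathcal O(\Gamma)$. By (3) and Theorem B, this module is dual to $\mathcal H/\hbar\mathcal H$. The functional attached to $w\in W$ is the action of $w$ on $A=FR(S)$, followed by evaluation at $n=1$.

Modulo $\hbar$, formula (4) gives $s_i=\sum_{n\ge0}h_i^nE^{(n)}$. This is a ring homomorphism of $\mathcal O(\Gamma)$, by the Leibniz rule for the $E^{(n)}$. Therefore $\mathcal O(\Gamma)\to\prod_WS_0$ is a ring embedding with image $H^*_{T^\vee}(G^\vee/B^\vee;\mathbb Z)$.

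The nonequivariant statements follow by specializing to $\xi=\psi$, since both spaces have affine pavings. ∎
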